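\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathpazo}
\usepackage[colorlinks=true,linkcolor=red,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\E}{\mathbb E}
\newcommand{\CH}{\mathsf{CH}}

\begin{document}

\title{Exact and Approximate $k$-Clique Are Equivalent\\ for Polynomial Running-Time Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\sc $k$-Clique} problem asks whether an $n$-vertex graph has $k$ pairwise adjacent vertices. Lin, Ren, Sun and Wang proved that approximating it within a constant factor takes time $n^{\Omega(\log k)}$ under the Exponential Time Hypothesis. That hypothesis has now been refuted, and a recent replacement assumes that the exact problem takes time $n^{\Omega(k)}$.

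We prove a polynomial lower bound on the exponent from the weakest possible assumption: constant-factor approximation takes time $n^{k^{\Omega(1)}}$ \emph{if and only if} the exact problem does. Under the same assumption, finding a clique of size $g(k)$ takes time $n^{g(k)^{\Omega(1)}}$ for every reasonable function $g$ above a fixed power of $\log k$. Both results come from a gap-producing self-reduction that increases the parameter only polynomially and has size $f(k)n^{O(k^\eps)}$, for any $\eps>0$.

We do not reach the optimal exponent $\Omega(k)$. We show that any lower bound on the exponent beyond $O(\sqrt k)$ would imply the Parameterized Inapproximability Hypothesis.
\end{abstract}

\section{Introduction}

This paper concerns the time needed to approximate {\sc $k$-Clique}. We are given an $n$-vertex graph that contains a clique of size $k$, and we want a clique of size $k/c$ for a constant $c>1$. Exhaustive search takes time $n^{O(k)}$. The question is how far the exponent can be lowered, if the running time may also contain an arbitrary computable factor $f(k)$.

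Chalermsook et al.~\cite{CCK17} showed that a linear exponent is necessary under {\sf Gap-ETH}. Lin~\cite{Lin21} proved that the problem is {\sf W[1]}-hard. Lin, Ren, Sun and Wang~\cite{LRSW22} then obtained the exponent $\Omega(\log k)$ under the Exponential Time Hypothesis ({\sf ETH}). Under the same hypothesis, the exponent was raised to $k^{\Omega(1/\log\log k)}$~\cite{LRSW23}, to $k^{1-o(1)}$~\cite{GLRSW}, and to $k/\operatorname{polylog}k$~\cite{BKM25}. In October 2026, two independent preprints refuted {\sf ETH}, and with it {\sf Gap-ETH}~\cite{Ope26,Cla26}. These running-time bounds therefore need a new basis.

The natural basis is the hardness of exact {\sc $k$-Clique}, and two kinds of reduction from it are known. The first kind has size $f(k)n^{O(1)}$ and proves {\sf W[1]}-hardness, for the ratio $k^{o(1)}$~\cite{KK22,CFLL25} and recently for $k^{1-\eps}$~\cite{CLZ26}. These reductions increase the parameter at least exponentially, so they do not give a polynomial exponent. The second kind appears in the note~\cite{Lae26}. It rules out every nontrivial FPT approximation under the \emph{Clique Hypothesis}, which says that the exact problem has no $n^{o(k)}$-time algorithm. That reduction has size $n^{O(k/b)}$ with $b\le(\log k)^{1/4}$. It would therefore give no lower bound if exact {\sc $k$-Clique} turned out to be solvable in time $n^{O(k/\log k)}$. The sharp form of the Clique Hypothesis has already been refuted~\cite{VWZ26}, so it is natural to ask:

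\begin{center}
\emph{Does every polynomial lower bound on the exponent of exact {\sc $k$-Clique}\\ imply a polynomial lower bound on the exponent of approximating it?}
\end{center}

Our main result answers this question.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there is $\gamma>0$ with the following property. Suppose that {\sc $k$-Clique} cannot be solved in time $f(k)n^{O(k^\delta)}$ for any computable $f$. Then for every constant $c>1$ and every computable $f$, no algorithm running in time $f(k)n^{O(k^\gamma)}$ distinguishes graphs with a $k$-clique from graphs with no clique of size at least $k/c$.
\end{theorem}

An exact algorithm also solves the approximate problem. Hence \emph{constant-factor approximation requires time $n^{k^{\Omega(1)}}$ if and only if exact {\sc $k$-Clique} does}, and the assumption of Theorem~\ref{thm:main} is necessary for a conclusion of this form. Compared with the main theorem of~\cite{LRSW22}, the exponent rises from logarithmic to polynomial, and {\sf ETH} is replaced by one of its consequences that has not been refuted.

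The same reduction handles ratios as large as $k/\operatorname{polylog}k$.

\begin{theorem}\label{thm:large}
Take $\delta$, $\gamma$ and the assumption of Theorem~\ref{thm:main}. Let $g$ be a computable nondecreasing integer function such that $(\log k)^{1/\gamma}\le g(k)\le k$ and $g(k+1)\le 2g(k)$ for all large $k$. Then for every computable $f$, no algorithm running in time $f(k)n^{O(g(k)^\gamma)}$ distinguishes graphs with a $k$-clique from graphs with no clique of size $g(k)$.
\end{theorem}

In particular, the bound $n^{\Omega(\log k)}$ of~\cite{LRSW22} holds even for finding a clique whose size is a fixed power of $\log k$.

Our exponent is small: the proof gives $\gamma=\exp(-O(\delta^{-2}\log^3(2/\delta)))$. If one assumes the full Clique Hypothesis, the parameters in~\cite{Lae26} give the larger exponent $k^{1/4}$, and we do not improve that number. The ideal statement would derive the exponent $\Omega(k)$ from the Clique Hypothesis. We have not proved it, and our last result identifies an obstacle.

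\begin{theorem}\label{thm:pih}
Suppose that for some constant $c>1$, no algorithm running in time $f(k)n^{O(\sqrt k)}$, with $f$ computable, distinguishes graphs with a $k$-clique from graphs with no clique of size at least $k/c$. Then the Parameterized Inapproximability Hypothesis ({\sf PIH}) holds.
\end{theorem}

The corresponding theorem of~\cite{LRSW22} has $k/\log k$ in place of $\sqrt k$. To our knowledge, it is open whether the Clique Hypothesis implies {\sf PIH}.

\subsection{Our Techniques}

\noindent\textbf{Recovery from pairs.}
We use the framework of~\cite{Lin21,CFLL25,CLZ26,Lae26}. The output graph has $K$ groups of vertices, called \emph{sites}. A vertex at a site lists the values of some linear forms in the $k$ encoded vertices of a purported clique. Two sites together may recover some of these $k$ vertices and check the edges between them. We need any $r$ sites to check all the edges. The number of forms per site determines the size of the output, and $r$ determines the new parameter.

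We need $k^\eps$ forms per site and $r=k^{O(1)}$. This is close to asking for two-server private information retrieval with queries of length $O(\log k)$ and answers of length $k^\eps$. The classical protocols with such short queries have answers of length $k^{1/2+\eps}$~\cite{BIK05}. The protocols of~\cite{DG16,PSM26} have much shorter answers, but their longer queries would make $r$ superpolynomial.
\medskip

\noindent\textbf{An approximate code of polynomial length.}
We index the coordinates by nearly orthogonal words $z\in\{\pm1\}^w$, where $w=O(\log k)$. For a target $x$, put $\sigma=\langle x,z\rangle/w$. As a function of $z$, the power $\sigma^w$ is very close to the indicator of $x$. Suppose that two sites hold additive shares of $\sigma,\sigma^2,\dots,\sigma^d$. We show that $\sigma^w$ is a difference of two polynomials, each using one site's shares and each of degree only $2w/d$ in $\sigma$. A site can then supply everything needed with $k^{O((\log d)/d)}$ forms.

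Exact shares of $\sigma^d$ would need masks of length $w^d$. We use only $O(w)$ sampled monomials, and we cancel the sampling error, up to an exponentially small remainder, by a Taylor polynomial of low degree. Multiplying the answers by low-degree polynomials is an idea from~\cite{BIK05,WY07,DG16}. Shifting a random mask by a feature vector of the index is also the form of the queries in~\cite{DG16,PSM26}. Our proof uses none of these results.
\medskip

\noindent\textbf{Consistency.}
Our recovery is only approximate, so we encode the vertices by real vectors that are far apart. To make different pairs of sites recover the same vertex, we guess the Gram matrix of the $k$ encodings and check inner products. This adapts the squaring trick of Abboud, Lewi and Williams~\cite{ALW14}. A disperser creates the gap, as in~\cite{Zuc96,CCK17,LRSW22}. Theorem~\ref{thm:pih} is an application of birthday repetition~\cite{AIM14}.

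\subsection{Organization of the Paper}

Section~\ref{sec:pre} fixes definitions and states two standard lemmas, which are proved in Appendix~\ref{app}. Section~\ref{sec:main} constructs the reduction and proves Theorem~\ref{thm:main}. Sections~\ref{sec:large} and~\ref{sec:pih} prove Theorems~\ref{thm:large} and~\ref{thm:pih}. Section~\ref{sec:conc} lists what remains open.

\section{Preliminaries}\label{sec:pre}

Algorithms are deterministic, $\log$ has base $2$, and $\omega(G)$ is the clique number of $G$. The letter $f$ denotes a computable function that may change from line to line. Constants in $O(\cdot)$ may depend on the fixed numbers $c,\delta,\eps$.

\subsection{Problems}

\begin{itemize}
\item {\sc $k$-Clique}. Given an $n$-vertex graph $G$ and an integer $k$, decide whether $\omega(G)\ge k$.
\item {\sc Gap-clique}$(k,r)$. Distinguish the case $\omega(G)\ge k$ from the case $\omega(G)<r$.
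\end{itemize}

In both problems we may assume that $G$ is $k$-partite, with parts $V_1,\dots,V_k$. To arrange this, take $k$ copies of the vertex set and join copies of adjacent vertices that lie in different parts. The new clique number is $\min(k,\omega(G))$.

An algorithm that finds a clique of size at least $r$ whenever $\omega(G)\ge k$ also solves {\sc Gap-clique}$(k,r)$: run it with a clock and check its output. So our lower bounds apply to the search problem as well.

\subsection{Hypotheses}

\begin{hypothesis}[$\CH_\delta$]
{\sc $k$-Clique} has no algorithm with running time $f(k)n^{O(k^\delta)}$.
\end{hypothesis}

For every $\delta<1$, this is weaker than assuming that there is no $f(k)n^{o(k)}$-time algorithm. The latter assumption is a consequence of {\sf ETH}~\cite{CHKX06}.

\begin{hypothesis}[{\sf PIH}~\cite{LRSZ20}, in the form used in~\cite{LRSW22}]
There is $\eta>0$ such that no $f(k)n^{O(1)}$-time algorithm distinguishes the following two kinds of $k$-partite graph: those with a $k$-clique, and those in which every choice of one vertex per part spans at most $(1-\eta)\binom k2$ edges.
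\end{hypothesis}

\subsection{Nearly Orthogonal Words and Dispersers}

\begin{lemma}\label{lem:words}
If $w\ge 8\ln(2n)$, then one can find in time $2^{O(w)}$ a set of $n$ words in $\{\pm1\}^w$ such that $|\langle x,z\rangle|\le w/2$ for any two distinct words $x,z$.
\end{lemma}

\begin{lemma}\label{lem:disp}
Let $U$ be a finite set, $p\in(0,1)$ and $K\ge|U|$. There are subsets $I_1,\dots,I_K\subseteq U$, each of size at most $\lceil(1+\ln K)/p\rceil$, such that $\bigl|\bigcup_{t\in R}I_t\bigr|>(1-p)|U|$ for every $R\subseteq[K]$ with $|R|\ge|U|$.
\end{lemma}

\section{A Polynomial Exponent for Constant Gap {\sc $k$-Clique}}\label{sec:main}

The aim of this section is the following unconditional reduction.

\begin{theorem}\label{thm:red}
For every rational $\eps\in(0,1)$ there are an integer $C=\exp(O(\eps^{-2}\log^3(2/\eps)))$ and an algorithm with the following behavior. Its input is an $n$-vertex $k$-partite graph $G$, with $k$ sufficiently large, and an integer $K\ge k^C$. In time $f(k,K)\,n^{O(k^\eps\log K)}$ it outputs a graph $H$ such that:
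\begin{itemize}
\item (Completeness.) If $\omega(G)=k$, then $\omega(H)=K$.
\item (Soundness.) If $\omega(G)<k$, then $\omega(H)<k^C$.
\end{itemize}
\end{theorem}

The constants in the bounds on $C$ and $\gamma$ are absolute.

\subsection{Splitting a Power between Two Sites}

Write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$. This norm is submultiplicative. Let $\phi=(\phi_1,\dots,\phi_d)$ and $\psi=(\psi_1,\dots,\psi_d)$ be tuples of variables.

\begin{lemma}\label{lem:split}
Let $d\ge2$ and $w\ge1$. There are polynomials $P_w\in\mathbb Q[\sigma,\phi]$ and $Q_w\in\mathbb Q[\sigma,\psi]$ such that
\begin{equation}\label{eq:split}
Q_w(\sigma,\phi_1+\sigma,\phi_2+\sigma^2,\dots,\phi_d+\sigma^d)-P_w(\sigma,\phi_1,\dots,\phi_d)=\sigma^w .
\end{equation}
Both have total degree at most $w$, degree at most $2w/d$ in $\sigma$, and norm at most $2^{12w}$.
\end{lemma}

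\begin{proof}
For $w\le d$, take $P_w=\phi_w$ and $Q_w=\psi_w$. For $w>d$ we use induction. Put $m=\lfloor w/2\rfloor$. Since $w\ge3$, we have $m+2\le w\le 2m+1$. Define formal power series in $\tau$ by
\[
E=\exp\Bigl(\sum_{j=1}^m\frac{P_j\tau^j}{j}\Bigr),\qquad
F=\exp\Bigl(\sum_{j=1}^m\frac{Q_j\tau^j}{j}\Bigr).
\]
Let $E_a,\bar E_a,F_a,\bar F_a$ be the coefficients of $\tau^a$ in $E,1/E,F,1/F$, respectively. They are zero for $a<0$. Set
\begin{align*}
P_w&=w(w-1)\sum_{a=m+1}^{w}E_a\,(\bar E_{w-a}-\sigma\bar E_{w-a-1}),\\
Q_w&=-w(w-1)\sum_{a=0}^{m}(F_a-\sigma F_{a-1})\,\bar F_{w-a}.
\end{align*}
Thus $P_w$ involves only $\sigma$ and $\phi$, and $Q_w$ involves only $\sigma$ and $\psi$.

\medskip\noindent\textbf{The identity.}
Substitute $\psi_j=\phi_j+\sigma^j$. By induction $Q_j-P_j=\sigma^j$ for $j\le m$, so
\begin{equation}\label{eq:ratio}
\frac EF=\exp\Bigl(-\sum_{j\le m}\frac{\sigma^j\tau^j}{j}\Bigr)
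=(1-\sigma\tau)\exp\Bigl(\sum_{j>m}\frac{\sigma^j\tau^j}{j}\Bigr).
\end{equation}
Modulo $\tau^{m+1}$, this gives $E=(1-\sigma\tau)F$ and $1/F=(1-\sigma\tau)/E$. Hence
\[
E_a=F_a-\sigma F_{a-1}\quad\text{and}\quad \bar F_a=\bar E_a-\sigma\bar E_{a-1}\qquad\text{for } a\le m .
\]
If $a>m$, then $w-a\le m$. Therefore
\[
Q_w-P_w=-w(w-1)\sum_{a=0}^wE_a\bar F_{w-a}.
\]
The sum is the coefficient of $\tau^w$ in $E/F$. Modulo $\tau^{2m+2}$, the last exponential in~\eqref{eq:ratio} equals $1+\sum_{j>m}\sigma^j\tau^j/j$. Since $m+2\le w\le 2m+1$, the coefficient is $\sigma^w(\frac1w-\frac1{w-1})=-\sigma^w/(w(w-1))$. This proves~\eqref{eq:split}.

\medskip\noindent\textbf{The degrees.}
The polynomial $P_w$ is a linear combination of products $\sigma^eP_{j_1}\cdots P_{j_s}$ with $e\in\{0,1\}$, all $j_i\le m$, and $e+\sum_i j_i=w$. So its total degree is at most $w$.

We show by induction that its degree in $\sigma$ is at most $2w/d-1$ when $w>d$. Factors with $j_i\le d$ do not contain $\sigma$. Count the other factors in a product.
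\begin{itemize}
\item If there are none, the degree is at most $1$.
\item If there is one, the degree is at most $1+(2m/d-1)\le w/d$.
\item If there are at least two, the degree is at most $1+2w/d-2$.
\end{itemize}
Each bound is at most $2w/d-1$, because $w>d$. The same argument applies to $Q_w$.

\medskip\noindent\textbf{The norms.}
Suppose that $\kappa\ge1$ and $\|P_j\|,\|Q_j\|\le\kappa^j$ for $j\le m$. Each of $E_a,\bar E_a,F_a,\bar F_a$ then has norm at most $\kappa^a$, which is the coefficient of $\tau^a$ in $\exp(\sum_{j\ge1}\kappa^j\tau^j/j)=1/(1-\kappa\tau)$. It follows that
\[
\|P_w\|,\|Q_w\|\le 2w^3\kappa^w\le w^4\kappa^w .
\]
Put $\kappa_0=1$ and $\kappa_l=\kappa_{l-1}2^{4(l+1)/2^l}$. If $2^l\le w<2^{l+1}$, then $m<2^l$ and $w^4\le(\kappa_l/\kappa_{l-1})^w$. By induction on $l$, both norms are at most $\kappa_l^w$ for all $w<2^{l+1}$. Finally, $\sum_{l\ge1}4(l+1)/2^l=12$, so $\kappa_l\le2^{12}$.
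\end{proof}

\subsection{An Approximate Code of Polynomial Length}

We view a vector in $\mathbb Z^k$ as a linear form, and write $e_i$ for the $i$-th unit vector.

\begin{definition}
A finite set $\cL\subseteq\mathbb Z^k$ \emph{recovers} $i\in[k]$ if its linear span contains a vector $\rho$ with $\|\rho-e_i\|_1\le1/10$.
\end{definition}

This condition is a linear program with rational data. It is therefore decidable, and $\rho$ can be taken to be a rational combination of $\cL$. The \emph{collision probability} of a random variable is the probability that two independent copies of it are equal.

\begin{lemma}\label{lem:code}
For every $\eps\in(0,1)$ there is an integer $C_1=\exp(O(\eps^{-2}\log^3(2/\eps)))$ such that the following holds for all large $k$. There are a set $Y$ with $|Y|\le k^{C_1}$ and sets $\cL_y\subseteq\mathbb Z^k$, for $y\in Y$, with these properties.
\begin{enumerate}
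\item Each $\cL_y$ has at most $k^\eps$ vectors, and their entries have absolute value at most $2^{k^\eps}$.
\item For every $i\in[k]$ there is a random pair $(y,y')\in Y^2$ such that $\cL_y\cup\cL_{y'}$ recovers $i$ with probability at least $9/10$, and each of $y,y'$ has collision probability at most $k^\eps/|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an integer $d\ge 3$ with $27(\ln d)/d\le\eps/2$ and $d=O(\eps^{-1}\log(2/\eps))$. Define the constants
\[
\lambda=\bigl(2^{13}(d+2)\bigr)^{-d^2},\qquad B=10d^2/\lambda^2,\qquad\theta=1/B .
\]
Let $w$ be the least multiple of $d^2$ that is at least $8\ln(2k)$, and put
\[
q=w/d^2,\qquad h=B^2q .
\]
We will use the relations
\[
k\le e^{w/8}/2,\qquad w\le9\ln k,\qquad \theta^2h=q,\qquad \lambda^2\theta h=10w ,
\]
the second of which holds for large $k$. By Lemma~\ref{lem:words}, we may identify $[k]$ with a set $X\subseteq\{\pm1\}^w$ of nearly orthogonal words. A linear form is then a function on $X$.

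\medskip\noindent\textbf{Sampled monomials.}
For $j\in[d]$ and $l\in[h]$, let $\chi_{j,l}(z)$ be a product of $j$ coordinates of $z$, with all indices chosen independently and uniformly from $[w]$. The expectation of $\chi_{j,l}(x)\chi_{j,l}(z)$ is $(\langle x,z\rangle/w)^j$. By Hoeffding's inequality, the bound
\begin{equation}\label{eq:sample}
\Bigl|\frac1h\sum_{l=1}^h\chi_{j,l}(x)\chi_{j,l}(z)-\Bigl(\frac{\langle x,z\rangle}{w}\Bigr)^j\Bigr|\le\frac\lambda2
\end{equation}
fails with probability at most $2e^{-\lambda^2h/8}\le2e^{-w}$. Since $2dk^2e^{-w}<1$ for large $k$, we can fix the monomials so that~\eqref{eq:sample} holds for all $x,z\in X$ and all $j\in[d]$.

\medskip\noindent\textbf{The forms.}
Let $Y=\{\pm1\}^{[d]\times[h]}$. Then $|Y|=2^{dB^2q}\le k^{C_1}$ for $C_1=9B^2=\exp(O(d^2\log d))$. For $y\in Y$, define
\[
\phi^y_j(z)=\frac1{2\theta h}\sum_{l=1}^hy_{j,l}\,\chi_{j,l}(z).
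\]
Let $\cL_y$ consist of the integer-valued functions
\[
z\longmapsto\prod_{a\in A}z_a\cdot\prod_{j=1}^d\bigl(2\theta h\,\phi^y_j(z)\bigr)^{\alpha_j},
\]
where $A\subseteq[w]$ has size at most $3w/d$, and $\alpha_1,\dots,\alpha_d$ are nonnegative integers with sum at most $w$. Since $z_a^2=1$, the span of $\cL_y$ contains every product of a polynomial of degree at most $3w/d$ in $z$ with a polynomial of degree at most $w$ in $\phi^y(z)$.

For large $k$, the number of forms is at most
\[
(ed/3)^{3w/d}(w+1)^d\le k^{27(\ln d)/d}(w+1)^d\le k^\eps ,
\]
and their values have absolute value at most $h^w\le2^{k^\eps}$. This proves the first property.

\medskip\noindent\textbf{The random pair.}
Fix a target $x\in X$. Independently for each $(j,l)$, let $\xi_{j,l}$ be $1$ with probability $\theta$ and $0$ otherwise.
\begin{itemize}
\item If $\xi_{j,l}=1$, set $y_{j,l}=-\chi_{j,l}(x)$ and $y'_{j,l}=\chi_{j,l}(x)$.
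\item If $\xi_{j,l}=0$, let $y_{j,l}=y'_{j,l}$ be a uniform sign.
\end{itemize}
Each of $y,y'$ has independent coordinates with means $\pm\theta$. Its collision probability is therefore
\[
(1+\theta^2)^{dh}/|Y|\le e^{w/d}/|Y|\le k^\eps/|Y| .
\]

Write $\sigma(z)=\langle x,z\rangle/w$, and define
\begin{equation}\label{eq:delta}
\Delta_j(z)=\phi^{y'}_j(z)-\phi^y_j(z)-\sigma(z)^j
=\frac1{\theta h}\sum_{l=1}^h\xi_{j,l}\,\chi_{j,l}(x)\chi_{j,l}(z)-\sigma(z)^j .
\end{equation}
This is a polynomial of degree at most $d$ in $z$. We claim that, with probability at least $9/10$,
\begin{equation}\label{eq:good}
|\Delta_j(z)|\le\lambda\quad\text{and}\quad|\phi^{y'}_j(z)|\le d+1\qquad\text{for all }j\in[d],\ z\in X .
\end{equation}

Fix $j$ and $z$. By~\eqref{eq:sample}, $|\E\Delta_j(z)|\le\lambda/2$. The sum in~\eqref{eq:delta} has variance at most $\theta h$, and its centered terms have absolute value at most $1$. By Bernstein's inequality, $\Delta_j(z)$ deviates from its mean by more than $\lambda/2$ with probability at most $2e^{-\lambda^2\theta h/10}=2e^{-w}$.

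Next, $|\E\phi^{y'}_j(z)|\le1/2$, and $\phi^{y'}_j(z)$ is a sum of $h$ independent terms, each in an interval of length $1/(\theta h)$. By Hoeffding's inequality, it deviates from its mean by more than $d$ with probability at most $2e^{-2d^2\theta^2h}=2e^{-2w}$.

So~\eqref{eq:good} fails with probability at most $4dke^{-w}$, which is less than $1/10$ for large $k$.

\medskip\noindent\textbf{Recovery.}
Assume~\eqref{eq:good}. We have $\phi^{y'}_j-\Delta_j=\phi^y_j+\sigma^j$, so Lemma~\ref{lem:split} gives the following identity of functions of $z$:
\[
Q_w(\sigma,\phi^{y'}-\Delta)-P_w(\sigma,\phi^y)=\sigma^w .
\]
Expand the first term as a polynomial in the quantities $\sigma$, $\phi^{y'}_j$ and $\Delta_j$. Let $\widetilde Q$ be the sum of its terms of total degree at most $q$ in $\Delta_1,\dots,\Delta_d$, and put
\[
\rho=\widetilde Q-P_w(\sigma,\phi^y).
\]
In each term of $\widetilde Q$, the powers of $\sigma$ and of the $\Delta_j$ form a polynomial in $z$ of degree at most $2w/d+dq=3w/d$. The remaining factor has degree at most $w$ in $\phi^{y'}$. Thus $\widetilde Q$ lies in the span of $\cL_{y'}$. Likewise, $P_w(\sigma,\phi^y)$ lies in the span of $\cL_y$.

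It remains to bound the discarded terms. Take a monomial $\sigma^e\psi^\alpha$ of $Q_w$, so that $|\alpha|\le w$. At every $z\in X$ we have $|\sigma|\le1$. By~\eqref{eq:good}, the discarded part of this monomial has absolute value at most
\[
\sum_{\beta\le\alpha,\ |\beta|>q}\binom\alpha\beta\lambda^{|\beta|}(d+1)^{|\alpha|-|\beta|}\le\lambda^q(d+2)^w ,
\]
in multi-index notation. Summing over the monomials of $Q_w$ gives
\[
|\rho(z)-\sigma(z)^w|\le2^{12w}\lambda^q(d+2)^w=2^{-w}.
\]
Now $\sigma(x)=1$, and $|\sigma(z)|\le1/2$ for every other $z\in X$. Hence $\|\rho-e_x\|_1\le2k\,2^{-w}\le1/10$ for large $k$.
\end{proof}

To check an edge, a single pair of sites must recover both of its endpoints. We arrange this by taking pairs of codeword positions and grouping them with a disperser.

\begin{lemma}\label{lem:sites}
Let $\eps\in(0,1)$ be rational, let $C_1$ be as in Lemma~\ref{lem:code}, let $k$ be large, and let $K\ge r=k^{2C_1}$. In time $f(k,K)$ one can construct sets $\cS_1,\dots,\cS_K\subseteq\mathbb Z^k$ with these properties.
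\begin{enumerate}
\item Each $\cS_t$ has $O(k^{3\eps}\log K)$ vectors, and their entries have absolute value at most $2^{k^\eps}$.
\item For all $i,j\in[k]$ and every $R\subseteq[K]$ with $|R|\ge r$, there are distinct $t,t'\in R$ such that $\cS_t\cup\cS_{t'}$ recovers both $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:disp} with $U=Y^2$ and $p=k^{-2\eps}/16$. Let $\cS_t$ be the union of the sets $\cL_{y_1}\cup\cL_{y_2}$ over $(y_1,y_2)\in I_t$. The first property follows.

Fix $i,j$ and $R$, and put $W=\bigcup_{t\in R}I_t$. Then $|Y^2\setminus W|\le p|Y|^2$. Draw the pair $(y_1,y_1')$ for $i$ and, independently, the pair $(y_2,y_2')$ for $j$. The variable $(y_1,y_2)$ has collision probability at most $k^{2\eps}/|Y|^2$. By the Cauchy--Schwarz inequality,
\[
\Pr[(y_1,y_2)\notin W]\le\sqrt{p\,k^{2\eps}}=1/4 .
\]
The same holds for $(y_1',y_2')$. So with probability at least $1-2/4-2/10>0$, both points lie in $W$ and both recoveries succeed. Choose $t,t'\in R$ with $(y_1,y_2)\in I_t$ and $(y_1',y_2')\in I_{t'}$. If $t=t'$, then $\cS_t$ alone recovers $i$ and $j$, and we replace $t'$ by any other element of $R$.

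There are finitely many families within the size bounds obtained above, and the second property is decidable. Exhaustive search therefore finds a suitable family.
\end{proof}

\subsection{Reduction from {\sc $k$-Clique} to Gap {\sc Clique}}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Apply Lemma~\ref{lem:sites} with $\eps/4$ in place of $\eps$, and put $C=2C_1$ and $r=k^C$. Whenever $t\ne t'$ and $\cS_t\cup\cS_{t'}$ recovers $i$, fix rational coefficients $\mu_L,\mu'_L$, depending on $\{t,t'\}$ and $i$, such that
\begin{equation}\label{eq:rho}
\rho=\sum_{L\in\cS_t}\mu_LL+\sum_{L\in\cS_{t'}}\mu'_LL\qquad\text{satisfies}\qquad\|\rho-e_i\|_1\le1/10 .
\end{equation}

Let $D=\lceil8\ln(2n)\rceil$. By Lemma~\ref{lem:words}, we can assign a word $\enc(v)\in\{\pm1\}^D$ to each vertex $v$ of $G$ so that
\begin{equation}\label{eq:far}
\|\enc(u)-\enc(v)\|_2\ge\sqrt D\qquad\text{for }u\ne v .
\end{equation}

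\medskip\noindent\textbf{Construction of the Graph.}
A vertex of $H$ is a triple $(\Gamma,t,a)$, where:
\begin{itemize}
\item $\Gamma$ is a symmetric $k\times k$ integer matrix with entries in $[-D,D]$;
\item $t\in[K]$ is a site;
\item $a$ assigns to each $L\in\cS_t$ a vector $a(L)\in\mathbb Z^D$ with entries of absolute value at most $k\,2^{k^{\eps/4}}$, such that $\langle a(L),a(L')\rangle=L^{\mathsf T}\Gamma L'$ for all $L,L'\in\cS_t$.
\end{itemize}
Two vertices $(\Gamma,t,a)$ and $(\Gamma',t',a')$ are adjacent if $\Gamma=\Gamma'$, $t\ne t'$, and the following three tests pass.
\begin{enumerate}
\item $\langle a(L),a'(L')\rangle=L^{\mathsf T}\Gamma L'$ for all $L\in\cS_t$ and $L'\in\cS_{t'}$.
\item For each $i$ recovered by $\cS_t\cup\cS_{t'}$, the vector
\[
b=\sum_{L\in\cS_t}\mu_L\,a(L)+\sum_{L\in\cS_{t'}}\mu'_L\,a'(L),
\]
with the coefficients of~\eqref{eq:rho}, is within Euclidean distance $\sqrt D/10$ of $\enc(v)$ for some $v\in V_i$. By~\eqref{eq:far} this $v$ is unique, and we say that the pair \emph{decodes} $v$.
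\item The vertices decoded by the pair are pairwise adjacent in $G$.
\end{enumerate}

There are at most $(2D+1)^{k^2}\le f(k)\,n$ choices of $\Gamma$. The map $a$ consists of $O(Dk^{3\eps/4}\log K)$ integers of $O(k^{\eps/4})$ bits each. So $H$ has at most $f(k,K)\,n^{O(k^\eps\log K)}$ vertices. Testing a pair takes time $f(k,K)\,n^{O(1)}$, which gives the stated running time.

\medskip\noindent\textbf{Completeness.}
Let $v_1\in V_1,\dots,v_k\in V_k$ form a clique. Let $\Gamma$ be the Gram matrix of their encodings, and at every site put $a(L)=\sum_lL_l\enc(v_l)$. All the conditions on inner products hold. In the second test, $b=\sum_l\rho_l\enc(v_l)$, so
\[
\|b-\enc(v_i)\|_2\le\|\rho-e_i\|_1\sqrt D\le\sqrt D/10 .
\]
Thus every decoded vertex is one of $v_1,\dots,v_k$, and the third test passes. This gives a clique of size $K$. No clique is larger, because a clique has at most one vertex per site.

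\medskip\noindent\textbf{Soundness.}
Suppose that $H$ has a clique of size $r$. Its vertices have the form $(\Gamma,t,a_t)$, with one common $\Gamma$ and with $t$ ranging over a set $R$ of $r$ sites. For all $t,t'\in R$, equal or not, and all $L\in\cS_t$ and $L'\in\cS_{t'}$, we have $\langle a_t(L),a_{t'}(L')\rangle=L^{\mathsf T}\Gamma L'$. By bilinearity, any real coefficients $\nu_{t,L}$ satisfy
\begin{equation}\label{eq:gram}
\Bigl\|\sum_{t\in R}\sum_{L\in\cS_t}\nu_{t,L}\,a_t(L)\Bigr\|_2^2=\zeta^{\mathsf T}\Gamma\zeta\le D\,\|\zeta\|_1^2,
\qquad\text{where }\zeta=\sum_{t\in R}\sum_{L\in\cS_t}\nu_{t,L}\,L .
\end{equation}

Suppose that two pairs of sites in $R$ both recover $i$. Let $\rho,\tilde\rho$ be their combinations in~\eqref{eq:rho}, let $b,\tilde b$ be their vectors in the second test, and let $v,\tilde v\in V_i$ be the vertices they decode. Since $\|\rho-\tilde\rho\|_1\le1/5$, inequality~\eqref{eq:gram} gives $\|b-\tilde b\|_2\le\sqrt D/5$. Hence
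\[
\|\enc(v)-\enc(\tilde v)\|_2\le\Bigl(\frac1{10}+\frac15+\frac1{10}\Bigr)\sqrt D<\sqrt D ,
\]
and $v=\tilde v$ by~\eqref{eq:far}.

So all pairs in $R$ that recover $i$ decode the same vertex $v_i\in V_i$. By Lemma~\ref{lem:sites}, for any $i\ne j$ some pair in $R$ recovers both $i$ and $j$. The third test for that pair shows that $v_i$ and $v_j$ are adjacent. Therefore $\omega(G)=k$.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a rational $\eps\in[\delta/4,\delta/3]$, take $C$ from Theorem~\ref{thm:red}, and put $\gamma=\eps/C$. Suppose that {\sc Gap-clique}$(K,K/c)$ can be solved on $N$-vertex graphs in time $f(K)N^{O(K^\gamma)}$.

Given an instance of {\sc $k$-Clique} with $k$ large, apply Theorem~\ref{thm:red} with $K=\lceil c\rceil k^C$. The output has clique number either $K$ or less than $k^C\le K/c$, so the assumed algorithm decides the instance. We have $K^\gamma=O(k^\eps)$ and $\log K=O(k^\eps)$. The total time is therefore
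\[
f(k)\,n^{O(k^\eps\cdot\log K\cdot K^\gamma)}\le f(k)\,n^{O(k^{3\eps})}\le f(k)\,n^{O(k^\delta)} .
\]
The finitely many remaining values of $k$ are handled by exhaustive search in polynomial time. This contradicts $\CH_\delta$.
\end{proof}

\section{Inapproximability up to the Ratio $k/\operatorname{polylog}k$}\label{sec:large}

In Theorem~\ref{thm:red}, the soundness threshold does not depend on $K$, and the exponent of the size grows only as $\log K$. We can therefore take $K$ exponential in a small power of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Keep $\eps$, $C$ and $\gamma=\eps/C$ from the previous proof. Suppose that {\sc Gap-clique}$(K,g(K))$ can be solved in time $f(K)N^{O(g(K)^\gamma)}$.

Given an instance of {\sc $k$-Clique} with $k$ large, compute the least $K$ with $g(K)\ge k^C$. It exists because $g$ is unbounded, and it tends to infinity with $k$. The conditions on $g$ give
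\[
K\ge k^C,\qquad g(K)\le2k^C,\qquad \log K\le g(K)^\gamma\le2k^\eps .
\]
Theorem~\ref{thm:red} produces a graph whose clique number is either $K$ or less than $k^C\le g(K)$. The assumed algorithm then decides the instance in total time
\[
f(k)\,n^{O(k^\eps\cdot\log K\cdot g(K)^\gamma)}\le f(k)\,n^{O(k^\delta)} ,
\]
contradicting $\CH_\delta$.
\end{proof}

\section{From the Exponent $\sqrt k$ to {\sf PIH}}\label{sec:pih}

We group the parts into tuples of length about $\sqrt k$. Two random tuples then meet a linear-size matching of conflicts with constant probability.

\begin{proof}[Proof of Theorem~\ref{thm:pih}]
Assume that {\sf PIH} fails. Fix $c>1$ and put $\beta=1-1/c$. We solve {\sc Gap-clique}$(k,k/c)$ in time $f(k)n^{O(\sqrt k)}$, and we may assume that $k$ is large.

Let $G$ have parts $V_1,\dots,V_k$, and put $s=\lceil\sqrt k\,\rceil$. Say that two vertices of $G$ \emph{conflict} if they are distinct and nonadjacent. Build a graph $G'$ with one part $V_{S_1}\times\dots\times V_{S_s}$ for each $S\in[k]^s$. Two tuples in different parts are adjacent if no entry of the first conflicts with an entry of the second.

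\medskip\noindent\textbf{Completeness.}
A $k$-clique of $G$ determines one tuple in each part, and these tuples form a clique of $G'$.

\medskip\noindent\textbf{Soundness.}
Suppose that $\omega(G)<k/c$, and choose a tuple $u^S$ in each part of $G'$. For $i\in[k]$, let $\pi_i$ be the distribution of $u^S_a$ when $(S,a)\in[k]^s\times[s]$ is uniform subject to $S_a=i$. Let $v_i$ be a most likely value of $\pi_i$, and let $p_i$ be its probability. Two independent samples of $\pi_i$ differ, and hence conflict, with probability at least $1-p_i$.

Let $M$ be a maximal matching of pairs $\{i,j\}$ for which $v_i$ and $v_j$ conflict. The vertices $v_i$ with $i$ unmatched form a clique, so $|M|\ge\beta k/2$.

Draw $S,T\in[k]^s$ independently and uniformly. Call $(a,b)\in[s]^2$ a \emph{hit} if $S_a$ and $T_b$ both belong to the same pair of $M$; they may be equal. Let $Z_0$ be the number of hits, and let $Z$ be the number of hits for which $u^S_a$ and $u^T_b$ conflict. Then
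\[
\E Z\ge\frac{s^2}{k^2}\sum_{\{i,j\}\in M}\bigl((1-p_i)+(1-p_j)+p_ip_j\bigr)\ge\frac{s^2}{k^2}\,|M|\ge\frac\beta2 ,
\]
since each summand equals $1+(1-p_i)(1-p_j)$.

A given $(a,b)$ is a hit with probability at most $2/k$. Two distinct pairs $(a,b)$ and $(a',b')$ are both hits with probability at most $4/k^2$: condition on $S$ if $b\ne b'$, and on $T$ otherwise. Since $s^2\le4k$,
\[
\E Z^2\le\E Z_0^2\le\frac{2s^2}k+\frac{4s^4}{k^2}\le72 .
\]
Hence $\Pr[Z>0]\ge(\E Z)^2/\E Z^2\ge\beta^2/288$. The event $S=T$ has probability $k^{-s}$, which is at most $\beta^2/576$ for large $k$. So at least a fraction $\eta=\beta^2/576$ of the pairs of chosen tuples are nonadjacent.

\medskip
The graph $G'$ has $k^s$ parts and at most $(kn)^s$ vertices. Since {\sf PIH} fails, an FPT algorithm distinguishes the two cases for this $\eta$. Its running time on $G'$ is $f(k)n^{O(\sqrt k)}$.
\end{proof}

\section{Conclusion}\label{sec:conc}

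We have shown that a polynomial lower bound on the exponent holds for constant gap {\sc $k$-Clique} exactly when one holds for exact {\sc $k$-Clique}. The equivalence extends to ratios as large as $k/\operatorname{polylog}k$. Two quantitative questions remain.

\medskip\noindent\textbf{Question 1.}
Can Theorem~\ref{thm:main} be proved with $\gamma$ polynomial in $\delta$? Our exponential loss comes from the sampling accuracy $\lambda$ in Lemma~\ref{lem:code}.

\medskip\noindent\textbf{Question 2.}
Does the Clique Hypothesis imply that constant gap {\sc $k$-Clique} takes time $n^{\Omega(k)}$? By Theorem~\ref{thm:pih}, ruling out every exponent $O(\sqrt k)$ would already derive {\sf PIH} from the Clique Hypothesis.

\appendix
\section{Proofs of the Two Standard Lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:words}]
Choose the words greedily. By Hoeffding's inequality, each chosen word excludes at most a fraction $2e^{-w/8}\le1/n$ of $\{\pm1\}^w$. So a word remains available as long as fewer than $n$ have been chosen.
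\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:disp}]
Put $u=|U|$ and $s=\lceil(1+\ln K)/p\rceil$. Let each $I_t$ consist of $s$ independent uniform samples from $U$. Fix $R\subseteq[K]$ of size $u$ and $W\subseteq U$ of size at most $(1-p)u$. The probability that $I_t\subseteq W$ for all $t\in R$ is at most $e^{-psu}\le(eK)^{-u}$. There are at most $K^u2^u$ pairs $(R,W)$, so the total probability of failure is at most $(2/e)^u<1$.
\end{proof}

\end{document}
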